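\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\E}{\mathbb{E}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\G}{\boldsymbol{G}}
\newcommand{\bH}{\boldsymbol{H}}
\newcommand{\bT}{\boldsymbol{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\hP}{\widehat{\mathcal{P}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\drec}{d_{\rm rec}}
\newcommand{\hd}{\widehat{d}}
\newcommand{\hm}{\widehat{m}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hZ}{\widehat{Z}}
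\newcommand{\KL}{\mathrm{KL}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Bal}{\mathtt{Bal}}
\newcommand{\Forget}{\mathtt{Forget}}
\newcommand{\Trial}{\mathtt{Trial}}
\newcommand{\Sampler}{\mathtt{Sampler}}
\newcommand{\CQ}{\textbf{Q}}

\begin{document}

\title[Sampling symmetric Gibbs distributions up to reconstruction]{Sampling symmetric Gibbs distributions on sparse random graphs and hypergraphs up to the reconstruction threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a polynomial time algorithm for approximate sampling from symmetric Gibbs distributions on the sparse random graph and hypergraph, at every expected degree below the tree reconstruction threshold. The number of spins and the size of the hyperedges are arbitrary, the weight functions may be random, and hard constraints are allowed. For any fixed $A>0$, with probability $1-o(1)$ over the input, the output is within total variation distance $n^{-A}$ of the Gibbs distribution. The only further assumption is a weak form of contiguity with the teacher-student model, which is known for the standard examples.

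This replaces the uniqueness-type condition in Efthymiou's theorem for these distributions by the condition that the Cavity method predicts. Recent samplers reach this threshold for pairwise interactions on random regular graphs, and for colourings and satisfiability problems with large parameters. Our result covers, for instance, the Ising antiferromagnet and the Viana--Bray spin-glass on the Erd\H{o}s--R\'enyi graph throughout their replica symmetric phase, as well as colourings and NAE-$k$-SAT for all $q,k\ge3$.

The algorithm inserts the constraints one at a time. Its core is a recursive procedure that preserves the Gibbs distribution exactly and erases the information about one spin. Each level of the recursion halves this information at a constant factor in running time.

\medskip\noindent
{\bf Key words:} spin-system, spin-glass, sparse random (hyper)graph, approximate sampling, reconstruction.
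\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

The Cavity method predicts when the Gibbs distribution of a random constraint satisfaction problem can be sampled efficiently. As the expected degree $d$ grows, long-range correlations appear at the \emph{reconstruction threshold} $\drec$ of an associated random tree \cite{MM,PNAS}. Efficient sampling is expected to be possible for every $d<\drec$.

Efthymiou \cite{Ef} studied this question for the \emph{symmetric} Gibbs distributions on the sparse random hypergraph. This family includes the antiferromagnetic Ising and Potts models, colourings, NAE-$k$-SAT and diluted spin-glasses. His algorithm inserts the constraints one at a time, and after each insertion it repairs the configuration by propagating disagreements. The disagreements have to spread subcritically, which is a condition of uniqueness type and stops well short of $\drec$. For the $2$-spin model with couplings $J$, it reads $d\,\E|\tanh\beta J|<1$, whereas $d<\drec$ means $d\,\E\tanh^2\beta J<1$.

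The threshold has since been reached in two directions. Galanis and Zhang \cite{GZ} sample colourings of $G(n,d/n)$ for large $d$ and $q\ge d/\log d$, and they outline an extension to NAE-$k$-SAT for large $k$. They need fast decay of correlations, and they leave open the full range for the Ising antiferromagnet. Galanis, \v{S}tefankovi\v{c} and Zhang \cite{GSZ} treat general spin systems with one fixed pairwise interaction on random \emph{regular} graphs. Here we prove the prediction for the whole family considered in \cite{Ef}.

\subsection{General Results}\label{sec:results}

\subsubsection*{Gibbs distributions}
Fix integers $q,k\ge2$ and a distribution $\cP$ on weight functions $\psi:[q]^k\to\mathbb{R}_{\ge0}$. We call $\cP$ \emph{symmetric} if it is invariant under permutations of the $k$ coordinates and every $\psi$ in its support satisfies
\begin{equation}\label{eq:sym}
q^{-(k-1)}\sum\nolimits_{\tau:\ \tau_i=c}\psi(\tau)=1\qquad\text{for all }i\in[k],\ c\in[q].
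\end{equation}
Up to normalisation, this is condition SYM-2 of \cite{Ef}. We do not need invariance under permutations of the spins, which is SYM-1 there.

A \emph{constraint} $a$ on $V=[n]$ consists of a location $\partial a$, which is a $k$-tuple of distinct vertices, and a weight function $\psi_a$. We write $\psi_a(\sigma)$ for $\psi_a(\sigma_{\partial a})$. A \emph{factor graph} $G$ is a collection of constraints. Its Gibbs distribution on $[q]^V$ is
\[
\mu_G(\sigma)=\psi_G(\sigma)/Z(G),\qquad \psi_G(\sigma)=\prod\nolimits_{a\in G}\psi_a(\sigma),\qquad Z(G)=\sum\nolimits_\sigma\psi_G(\sigma).
\]
The random factor graph $\G=\G(n,m,k,\cP)$ has $m$ independent constraints, each with a uniformly random location and a weight function drawn from $\cP$. Its expected degree is $km/n$.

\subsubsection*{Reconstruction}
In the random tree $\bT(d,\cP)$, every vertex has a Poisson($d$) number of child constraints. Each of these has $k-1$ child vertices and a weight function drawn from $\cP$. The root gets a uniformly random spin. Below a vertex with spin $c$, the children in a constraint with weight function $\psi$ get the spins $\tau\in[q]^{k-1}$ with probability $q^{-(k-1)}\psi(c,\tau)$.

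We have \emph{non-reconstruction} if, given the weighted tree, the mutual information between the spin of the root and the spins at depth $h$ tends to zero in expectation as $h\to\infty$. By thinning the tree, this property is monotone in $d$. Let $\drec=\drec(\cP)$ be the supremum of the $d$ for which it holds.

\subsubsection*{Quiet planting}
Let $\phi(\sigma)=\E[\psi_a(\sigma)]$ for a random constraint $a$ of $\G$. In the \emph{teacher-student} pair $(\G^*,\sigma^*)$, the configuration $\sigma^*$ is uniform. Given $\sigma^*$, the $m$ constraints are independent, with density $\psi_a(\sigma^*)/\phi(\sigma^*)$ relative to those of $\G$. (The pair is undefined if $\phi(\sigma^*)=0$, which is exponentially unlikely.) We use the following condition, in which $\sigma\sim\mu_{\G}$.
\begin{description}
\item[Q] There are a constant $A_0$ and sets $\cC_n$ of factor graphs with $Z>0$, such that $\Pr[\G\in\cC_n]=1-o(1)$ and, for every event $\mathcal S$,
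\[
\Pr[\G\in\cC_n,\ (\G,\sigma)\in\mathcal S]\le n^{A_0}\Pr[(\G^*,\sigma^*)\in\mathcal S].
\]
\end{description}
This is the contiguity condition B.2 of \cite{Ef}, asked only of the input graph, and with a polynomial factor in place of an arbitrarily slowly growing one.

\subsubsection*{Results}
We count arithmetic on real numbers, and draws from explicit finite distributions, at unit cost.

\begin{theorem}\label{thm:main}
Let $\cP$ be symmetric, let $0<d<\drec(\cP)$ and let $A>0$. Let $m\le dn/k$, and assume that $\G=\G(n,m,k,\cP)$ satisfies $\CQ$. There are a constant $C=C(\cP,d,A,A_0)$ and a randomised algorithm with running time $O(n^C)$ such that, with probability $1-o(1)$ over the input $\G$, the distribution $\bar\mu$ of the output satisfies
\[
\|\bar\mu-\mu_{\G}\|_{\rm tv}\le n^{-A}.
\]
\end{theorem}

The proof of Theorem \ref{thm:main} appears in Section \ref{sec:mainproof}.

The main theorem of \cite{Ef} assumes condition B.1, which says $d(k-1)\mathcal R\le1-\delta$. Here $\mathcal R$ is the expectation of the largest total variation distance between two of the laws $q^{-(k-1)}\psi(c,\cdot)$. Two broadcasts from different root spins can be coupled so that the expected number of disagreements at depth $h$ is at most $(d(k-1)\mathcal R)^h$. Hence B.1 implies $d<\drec$. Theorem \ref{thm:main} also drops the tail condition B.3 on the weights, and it replaces the error $n^{-\delta/(55\log dk)}$ by any prescribed inverse polynomial.

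The price is the running time. Our exponent $C$ is large and depends on the model and on $A$. In their respective ranges, the algorithms of \cite{Ef,GZ,GSZ} take at most nearly quadratic time, and the last two have error $n^{-\omega(1)}$. We prove nothing for $d\ge\drec$.

\subsection*{Related work}
Sampling by inserting edges goes back to \cite{Ef12}. For Glauber dynamics on $G(n,d/n)$, see \cite{LY,Sch} for colourings and antiferromagnets, and \cite{LMRW,EZ} for spin-glasses. The latter results reach a constant fraction of the critical inverse temperature when $d$ is large. Besides \cite{GZ,GSZ}, the reconstruction threshold has been reached for independent sets in regular graphs of large degree \cite{GZind} and for random $k$-SAT with large $k$ \cite{kSAT}. These two distributions are not symmetric. Approximate counting is known up to or beyond this threshold in several cases \cite{BHLLR,Count}, but it does not yield a sampler. Decimation guided by local estimates of the marginals can fail strictly below $\drec$ \cite{HLM}.

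Several of our ingredients come from earlier work. Weighted insertions followed by one rejection step are a form of annealed importance sampling \cite{Neal}, and they are used in \cite{GZ,GSZ}. Our dummy constraints serve a purpose similar to that of the helper pair in \cite{GZ}. Recursion over instances with pinned vertices is familiar from \cite{Weitz,AJ}. We use the pinning lemma of \cite{Mon,RT}, the entropy argument of \cite{BG}, and an expansion of the tree recursion around the uniform distribution as in \cite{Sly}. The second moment argument restricted to small overlaps follows \cite{CEJKK,CKM}. To our knowledge, the procedure $\Forget$ and the inequality that makes it contract (Proposition \ref{prop:pool}) are new.

\subsection*{Notation}
We write $\KL$ for relative entropy, $I(\cdot\,;\cdot\mid\cdot)$ for conditional mutual information, and $\avg$ for a uniform average. Functions on $[q]$ carry the inner product $\langle f,g\rangle=\avg_cf(c)g(c)$, and $\cH$ is the space of those with mean zero. For a distribution $p$ on $[q]$, let $\chi^2(p)=\|qp-1\|^2$. Pinsker's inequality gives $\chi^2(p)\le2q\,\KL(p\|\mathrm{uniform})$. Let $e_c=q\Ind_c-1\in\cH$. We put $\kappa=q^k$, so that $\psi\le\kappa$ by \eqref{eq:sym}. Two vertices are adjacent if they share a constraint. Throughout, $n$ is sufficiently large.

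\section{Applications}\label{sec:apps}

Let $\bH(n,m,k)$ be the random $k$-uniform hypergraph with $m=\lfloor dn/k\rfloor$ hyperedges. We say that a distribution \emph{can be sampled efficiently} if, for every fixed $A$, a polynomial time algorithm has total variation error at most $n^{-A}$ with probability $1-o(1)$ over the input. The results below need no contiguity assumption, and they also hold for the binomial random (hyper)graph. Their proofs appear in Section \ref{sec:appproofs}.

\subsubsection*{The antiferromagnetic Ising and Potts models, and colourings}
In the $q$-state Potts model with $\beta\in[-\infty,0)$, every monochromatic hyperedge contributes the factor $e^\beta$. The Ising model is the case $q=2$. The case $\beta=-\infty$ is the uniform distribution on proper colourings, and there we exclude $q=k=2$.

\begin{theorem}\label{thm:potts}
For all $q,k\ge2$ and $d<\drec$, the antiferromagnetic Potts model on $\bH(n,m,k)$ can be sampled efficiently. In particular, the Ising antiferromagnet on the random graph can be sampled efficiently whenever $d\tanh^2(\beta/2)<1$.
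\end{theorem}

For the Ising model on graphs, \cite{Ef} requires $d\tanh(|\beta|/2)<1$. For $q=3$ and $k=2$, the preprint \cite{OAI} shows that $\drec=(2+e^\beta)^2/(1-e^\beta)^2$. Together with that result, Theorem \ref{thm:potts} samples $3$-colourings for all $d<4$, while \cite{Ef} requires $d<2$.

\subsubsection*{NAE-$k$-SAT}
Here each hyperedge is a clause with uniformly random signs, and it must contain both a true and a false literal.

\begin{theorem}\label{thm:nae}
For all $k\ge3$ and $d<\drec$, the uniform distribution on the NAE-satisfying assignments can be sampled efficiently.
\end{theorem}

For large $k$ we have $\drec=(1+o(1))2^{k-1}\log k$ \cite{MRT}, while \cite{Ef} requires $d<(2^{k-1}-1)/(k-1)$.

\subsubsection*{The $k$-spin model}
Here the spins are $\pm1$, and a hyperedge $a$ contributes the factor $\exp(\beta J_a\prod_{y\in\partial a}\sigma_y)$, where the $J_a$ are independent standard Gaussians.

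\begin{theorem}\label{thm:spin}
For all even $k\ge2$, all $\beta>0$ and $d<\drec$, the $k$-spin model on $\bH(n,m,k)$ can be sampled efficiently. In particular, the Viana--Bray model, which is the case $k=2$, can be sampled efficiently whenever $d\,\E\tanh^2(\beta J)<1$.
\end{theorem}

For the Ising and Viana--Bray models on graphs, these ranges extend to the condensation threshold \cite{CEJKK}.

\section{Algorithmic Approach - High Level Description}\label{sec:high}

Suppose that we hold a sample $\sigma$ from $\mu_G$ and want to insert a constraint $a$. It is enough to have a Markov kernel that preserves $\mu_G$ and makes the spins at $\partial a$ almost independent of $\sigma$. We can then apply the kernel many times to $\sigma$, and select one of the outcomes with probability proportional to $\psi_a$. So the basic task is to \emph{forget} the spin at one vertex $v$.

Resampling a ball around $v$ does this only crudely. Close to $\drec$ the information decays so slowly that the radius would have to exceed the diameter of the graph. We therefore use a ball of constant radius $r$, and we recurse. We delete the constraints of the ball and forget the spins of its leaves, one after the other, in the graph that remains. Then we restore the deleted constraints by rejection sampling. Every step preserves the relevant Gibbs distribution exactly, so cycles and hard constraints cause no bias.

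\subsection{Non-reconstruction Vs Accuracy}
Suppose that the recursive calls leave an amount $\delta$ of information about each leaf. If these leaks were independent, non-reconstruction would give information at most $C\alpha^r\delta$ about the root, for some $\alpha<1$. The leaks are not independent, and we deal with this in two steps.

First, in the teacher-student model the locations of the constraints are correlated with the spins. We remove this correlation by adding many weak \emph{dummy constraints}, so that the average weight function becomes constant. We undo their effect at the very end.

Second, the recursive calls might leak information about relations among the leaves, rather than about single leaves. We therefore hide the leaves in a \emph{pool} of $M$ random vertices, and we forget the whole pool. By the chain rule, the total leak is at most $M\delta$. The recursive calls do not know where in the pool the leaves are. We show that this is enough: whatever form the leak takes, at most a fraction $1/(16M)$ of it reaches the root.

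\subsection{Plan of the Analysis}
Section \ref{sec:flat} introduces the dummy constraints, and Section \ref{sec:alg} describes the algorithm. In Section \ref{sec:mainproof} we deduce Theorem \ref{thm:main} from a bound on the error of the recursion. That bound is proved in Section \ref{sec:forget}, using the inequality for the pool from Section \ref{sec:pool}. Sections \ref{sec:tree} and \ref{sec:overlap} prove the estimates on trees and on overlaps that are needed along the way.

\section{Flat factor graphs}\label{sec:flat}

Fix $\cP$ and $d<\drec$. Let $\bar\psi=\E_{\cP}\psi$. For an integer $B\ge2\kappa$, define
\[
\psi^\circ=1-(\bar\psi-1)/B,\qquad \hP=\frac{\cP+B\delta_{\psi^\circ}}{1+B},\qquad \hd=(1+B)d.
\]
A constraint with weight function $\psi^\circ$ is a \emph{dummy}. We have $1/2\le\psi^\circ\le3/2$. The distribution $\hP$ is symmetric, and it is \emph{flat}, in the sense that
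\begin{equation}\label{eq:flat}
\E_{\hP}[\psi(\tau)]=1\qquad\text{for every }\tau\in[q]^k.
\end{equation}
So, given spins $\tau$ at a location, $\psi(\tau)\hP({\rm d}\psi)$ is a probability distribution. We refer to a draw from it as a \emph{planted weight}.

For $0\le t\le\hd$, the \emph{flat planted graph} $\G^*_t$ is generated as follows. Choose $\sigma^*$ uniformly. Independently, choose a Poisson($tn/k$) number of uniformly random locations. Give them independent planted weights. Conditional on $\G^*_t$, the configuration $\sigma^*$ has law $\mu_{\G^*_t}$. Let $\G_t$ be the same model with independent weights from $\hP$. The density of $\G^*_t$ relative to $\G_t$ is $\hZ=q^{-n}Z$.

For a weight function $\psi$, define $\Theta_\psi:\cH\to\cH$ by
\[
(\Theta_\psi f)(c)=q^{-(k-1)}\sum\nolimits_{\tau:\ \tau_1=c}\psi(\tau)f(\tau_2).
\]
This is the restriction of a doubly stochastic matrix. Under a symmetric distribution, any other ordered pair of coordinates gives an operator with the same law. In particular, $\Theta_\psi^{\sf T}$ has the same law as $\Theta_\psi$. Hence the map $\Xi(X)=\E[\Theta_\psi X\Theta_\psi^{\sf T}]$ is self-adjoint for the Hilbert--Schmidt inner product. We denote its norm by $\lambda(\cP)$ or $\lambda(\hP)$, according to the law of $\psi$. For a vertex $y$ of a weighted tree, $\Theta_y$ denotes the product of these operators along the path from the root to $y$.

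We need non-reconstruction in the following form. Let $\fm$ be any law on probability vectors on $[q]$. Take the unweighted tree underlying $\bT(t,\hP)$, cut at depth $h$. Give the vertices above depth $h$ independent uniform spins. Give each vertex $y$ at depth $h$ an independent vector $p_y\sim\fm$, and a spin drawn from $p_y$. Give the constraints planted weights. Let $p$ be the law of the spin of the root given the weighted tree and the vectors $p_y$, and put $x_h(\fm)=\E\chi^2(p)$. If $\fm$ is uniform on the point masses, this is the usual broadcast.

\begin{lemma}\label{lem:tree}
There are $B$, $\alpha<1$ and $C$ such that $\hd(k-1)\lambda(\hP)\le\alpha$ and
\[
x_h(\fm)\le C\alpha^hx_0(\fm)\qquad\text{for all }t\le\hd,\ h\ge0\text{ and }\fm.
\]
\end{lemma}

The proof of Lemma \ref{lem:tree} appears in Section \ref{sec:tree}. From now on, $B$ and $\alpha$ are fixed. We also need two facts about $\G^*_t$, both uniform in $t\le\hd$. Let $\upsilon$ be the uniform distribution on $[q]^M$.

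\begin{lemma}\label{lem:Z}
There are $c,C>0$ such that $\Pr[\hZ(\G^*_t)>x]\le n^C/x+\exp(-n^c)$ for all $x>0$.
\end{lemma}

\begin{lemma}\label{lem:density}
Let $A$ be a positive integer and let $\Lambda=eq^{4A}$. Fix $M$, and let $S\subset V$ have size at most $\log^3n$. Let $y_1,\dots,y_M$ be uniformly random distinct vertices outside $S$. Let $\pi$ be the law of $(\sigma^*_{y_1},\dots,\sigma^*_{y_M})$ given $\G^*_t$, $\sigma^*_S$ and the $y_j$. Then $\pi\le\Lambda\upsilon$ pointwise, with probability $1-O(n^{-A})$.
\end{lemma}

It is important that $\Lambda$ does not depend on $M$. The proofs of both lemmas appear in Section \ref{sec:overlap}.

\section{The Sampling Algorithm}\label{sec:alg}

\subsection{The process $\Forget$}
The process has two constant parameters, the radius $r\ge1$ and the pool size $M$. Its arguments are a level $L$, a factor graph $G$, a set $S$ of \emph{pinned} vertices and a vertex $v\notin S$. It acts on a configuration $\sigma$ with $\mu_G(\sigma)>0$, so it defines a Markov kernel $\Forget_L(G,S,v)$. It is given in Algorithm \ref{alg:forget}. The graph $G'$ in line 3 has the same vertex set as $G$, and the vertices of $U$ are isolated in it.

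\begin{algorithm}[ht]
\caption{$\Forget_L(G,S,v)$ applied to $\sigma$}\label{alg:forget}
\begin{algorithmic}[1]
\State $U\gets$ the vertices at distance less than $r$ from $v$; \ $T\gets$ the constraints that meet $U$
\State \textbf{if} $L=0$ or $k|T|>\log n$ \textbf{then return} $\sigma$
\State $G'\gets G\setminus T$; \ $Y\gets$ the vertices outside $S$ at distance exactly $r$ from $v$
\State add uniformly random vertices of $V\setminus(S\cup U\cup Y)$ to $Y$, to get $M'=\max\{M,|Y|\}$ vertices
\State put these vertices in uniformly random order $y_1,\dots,y_{M'}$ \Comment{the pool}
\State $K_0\gets$ the kernel that resamples the spins in $U\setminus S$ uniformly
\State $K_j\gets\Forget_{L-1}(G',\,S\cup\{y_1,\dots,y_{j-1}\},\,y_j)$ for $j=1,\dots,M'$
\State $\zeta\gets$ the result of applying $K_0,K_{M'},K_{M'-1},\dots,K_1$, in this order, to $\sigma$
\Loop
\State $\eta\gets$ the result of applying $K_1,\dots,K_{M'},K_0$, in this order, to $\zeta$
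\State with probability $\prod_{a\in T}(\psi_a(\eta)/\kappa)$, \textbf{return} $\eta$
\EndLoop
\end{algorithmic}
\end{algorithm}

Every round of the loop starts from the same $\zeta$ and uses fresh randomness.

\begin{lemma}\label{lem:rev}
$\Forget_L(G,S,v)$ terminates almost surely, leaves the spins in $S$ unchanged, and is reversible with respect to $\mu_G$.
\end{lemma}

\begin{proof}
We use induction on $L$, and we fix the pool. All the $K_j$ fix the spins in $S$ and are reversible with respect to $\mu_{G'}$. So the kernels $P$ of line 8 and $P^*$ of line 10 satisfy $\mu_{G'}(\sigma)P(\sigma,\zeta)=\mu_{G'}(\zeta)P^*(\zeta,\sigma)$. Let $\sigma\sim\mu_G$. Since $\mu_G\propto\mu_{G'}\psi_T$, the law of $\sigma$ given $\zeta$ is proportional to $P^*(\zeta,\sigma)\psi_T(\sigma)$. The loop is rejection sampling from this law, and its acceptance probability is positive. Hence the input and the output are conditionally independent and identically distributed given $\zeta$. This gives reversibility.
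\end{proof}

Let $\sigma\sim\mu_G$, and let $\sigma'$ be the output. We define the \emph{error} of the process to be
\[
\mathrm{err}_L(G,S,v)=I(\sigma_v;\sigma'\mid\sigma_S)\le\log q.
\]

\begin{lemma}\label{lem:chain}
Let $y_1,\dots,y_\ell\notin S$ be distinct, let $S_j=S\cup\{y_1,\dots,y_{j-1}\}$, and let $K_j=\Forget_L(G,S_j,y_j)$. Let $\sigma\sim\mu_G$, and obtain $\zeta$ by applying $K_\ell,\dots,K_1$, in this order, to $\sigma$. Then
\[
I(\sigma_{y_1},\dots,\sigma_{y_\ell};\zeta\mid\sigma_S)\le\sum\nolimits_{j\le\ell}\mathrm{err}_L(G,S_j,y_j).
\]
\end{lemma}

\begin{proof}
Let $\zeta_j$ be the output of $K_j$. The input of $K_j$ has law $\mu_G$, and it agrees with $\sigma$ on $S_j\cup\{y_j\}$. Also, $\zeta$ is obtained from $\zeta_j$ and independent randomness. Hence
\[
I(\sigma_{y_j};\zeta\mid\sigma_{S_j})\le I(\sigma_{y_j};\zeta_j\mid\sigma_{S_j})=\mathrm{err}_L(G,S_j,y_j).
\]
Sum over $j$ and use the chain rule.
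\end{proof}

The next proposition is the core of the analysis. Its proof appears in Section \ref{sec:forget}.

\begin{proposition}\label{prop:forget}
For every positive integer $A$ there are $r$, $M$ and $C$ such that the following holds for $L=\lceil A\log_2n\rceil$, all $t\le\hd$ and all $|S|\le k$. If $v$ is uniform in $V\setminus S$, then
\[
\E[\mathrm{err}_L(\G^*_t,S,v)]\le Cn^{-A}.
\]
Moreover, the expected running time of $\Forget_L(\G^*_t,S,v)$ applied to $\sigma^*$ is at most $n^C$.
\end{proposition}

\subsection{The processes $\Trial$ and $\Sampler$}
The process $\Trial$, given in Algorithm \ref{alg:trial}, takes a factor graph $G$ with $m$ constraints. It returns a configuration $\sigma$ and a weight $w$. It has a further parameter $N_0$. We write $\hm=(1+B)m$.

\begin{algorithm}[ht]
\caption{$\Trial(G)$}\label{alg:trial}
\begin{algorithmic}[1]
\State add $Bm$ dummy constraints to $G$, at independent uniformly random locations
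\State put all constraints in random order $a_1,\dots,a_{\hm}$, and let $\hG_i=\{a_1,\dots,a_i\}$
\State $\sigma_0\gets$ a uniformly random configuration
\For{$i=1,\dots,\hm$}
\State $(y_1,\dots,y_k)\gets\partial a_i$; \ $K_j\gets\Forget_L(\hG_{i-1},\{y_1,\dots,y_{j-1}\},y_j)$ for $j=1,\dots,k$
\State for $l=1,\dots,N_0$, independently, obtain $\eta^l$ by applying $K_1,\dots,K_k$, in this order, to $\sigma_{i-1}$
\State $w_i\gets\avg_l\psi_{a_i}(\eta^l)$; \ \textbf{if} $w_i=0$ \textbf{then} stop with $w=0$
\State $\sigma_i\gets\eta^l$, where $l$ is chosen with probability proportional to $\psi_{a_i}(\eta^l)$
\EndFor
\State \textbf{return} $\sigma=\sigma_{\hm}$ and $w=w_1\cdots w_{\hm}$
\end{algorithmic}
\end{algorithm}

Let $\phi^\circ=1-(\phi-1)/B$. This is the average of $\psi^\circ$ over all locations.

\begin{lemma}\label{lem:weight}
For fixed $a_1,\dots,a_{\hm}$, we have $\E[w_1\cdots w_i\Ind\{\sigma_i=x\}]=q^{-n}\psi_{\hG_i}(x)$ for all $i$ and $x$. Consequently,
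\begin{equation}\label{eq:weight}
\E[w\Ind\{\sigma=x\}\mid G]=q^{-n}\psi_G(x)\,\phi^\circ(x)^{Bm}.
\end{equation}
\end{lemma}

\begin{proof}
Assume the identity for $i-1$. The kernels $K_j$ preserve $\mu_{\hG_{i-1}}$, so the identity also holds with any $\eta^l$ in place of $\sigma_{i-1}$. Given the past and the $\eta^l$, the expectation of $w_i\Ind\{\sigma_i=x\}$ is $\psi_{a_i}(x)\avg_l\Ind\{\eta^l=x\}$. This proves the identity for $i$. Averaging over the locations of the dummies gives \eqref{eq:weight}.
\end{proof}

Finally, $\Sampler$ has constants $A_1,A_2,C_1,C_2,C_3$, which we choose in the next section. Let
\[
\Bal=\{\sigma:\ |\phi(\sigma)-1|\le A_1(\log n)/n\}.
\]
Call a trial \emph{bad} if it takes more than $n^{C_2}$ steps or if $w>n^{C_3}$. The algorithm $\Sampler$ runs at most $n^{C_1}$ independent trials, and it abandons each one after $n^{C_2}$ steps. If a trial is not bad, $w>0$ and $\sigma\in\Bal$, then it accepts $\sigma$ with probability
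\begin{equation}\label{eq:accept}
w\,\phi^\circ(\sigma)^{-Bm}\,n^{-C_3-A_2}.
\end{equation}
It outputs the first accepted configuration, or an arbitrary one if there is none. Its running time is polynomial on every input.

\section{Proof of Theorem \ref{thm:main}}\label{sec:mainproof}

\begin{proposition}\label{prop:trial}
For every $A'$ there are $r$, $M$, $L=O(\log n)$, $N_0=n^{O(1)}$, $C_2$ and $C_3$ such that, for all $m\le dn/k$, the process $\Trial(\G)$ satisfies $\E[w\Ind\{\mathrm{bad}\}]\le n^{-A'}$. The expectation is over both $\G$ and the trial.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:sym}, we have $|\phi(\sigma)-1|=O(\|\rho_\sigma-q^{-1}\|^2+1/n)$, where $\rho_\sigma$ is the empirical distribution of the spins. By Hoeffding's inequality, we can choose $A_1$ so that $\Pr[\sigma^*\notin\Bal]\le n^{-A-A_0-1}$. Then choose $A_2$ so that $\phi^{-m}$ and $(\phi^\circ)^{-Bm}$ are at most $n^{A_2}$ on $\Bal$. In particular, \eqref{eq:accept} is at most $1$.

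By $\CQ$ and Markov's inequality, all $G\in\cC_n$ outside a set of probability $O(1/n)$ satisfy
\begin{equation}\label{eq:bal}
\mu_G(\Bal)\ge1-n^{-A}/4.
\end{equation}
The density of $(\G,\sigma)$ relative to $(\G^*,\sigma^*)$ is $q^n\phi(\sigma)^m/Z(G)$. By $\CQ$, it is at most $n^{A_0}$ for almost all $G\in\cC_n$ and all $\sigma$ in the support of $\mu_G$. By \eqref{eq:bal}, this support meets $\Bal$. Hence
\begin{equation}\label{eq:Zlow}
q^{-n}Z(G)\ge n^{-A_3},\qquad\text{where }A_3=A_0+A_2.
\end{equation}

Apply Proposition \ref{prop:trial} with $A'=A+A_2+A_3+1$. For $x\in\Bal$ let
\[
\ell_G(x)=\phi^\circ(x)^{-Bm}\,\E[w\Ind\{\sigma=x,\ \mathrm{bad}\}\mid G].
\]
By Markov's inequality, $\sum_x\ell_G(x)\le n^{-A-A_3}/4$ for all $G$ outside a set of probability $O(1/n)$. By \eqref{eq:weight}, one trial accepts $x\in\Bal$ with probability
\[
n^{-C_3-A_2}\left(q^{-n}Z(G)\mu_G(x)-\ell_G(x)\right).
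\]
Put $\gamma=n^{-C_3-A_2}q^{-n}Z(G)$. Every $x$ is accepted with probability at most $\gamma\mu_G(x)$. By \eqref{eq:bal} and \eqref{eq:Zlow}, the total acceptance probability is at least $\gamma(1-n^{-A}/2)$. So the law of an accepted configuration is within $n^{-A}/2$ of $\mu_G$. With $C_1=C_3+A_2+A_3+1$, the probability that no trial is accepted is $e^{-\Omega(n)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trial}]
Let $\Pr^\circ$ be the law of lines 3--9 of $\Trial$ when $a_1,\dots,a_{\hm}$ are independent, with uniform locations and weights from $\hP$. The true law is obtained by conditioning on exactly $m$ of the weights coming from the component $\cP$ of the mixture. This event has probability $\Omega(n^{-1/2})$. So it suffices to make $\E^\circ[w\Ind\{\mathrm{bad}\}]$ smaller than any given power of $n$.

The configurations $\eta^l$ of step $i$ do not depend on $\psi_{a_i}$. By \eqref{eq:flat}, the conditional mean of $w_i$ given the past, $\partial a_i$ and the $\eta^l$ is therefore $1$. Hence $\Pr^w=w\cdot\Pr^\circ$ is a probability measure, and we have to bound $\Pr^w[\mathrm{bad}]$. Under $\Pr^w$, the location $\partial a_i$ is uniform and independent of the past, and the $\eta^l$ are generated as in line 6. By Lemma \ref{lem:weight}, the pair $(\hG_{i-1},\sigma_{i-1})$ is distributed as $(\G^*_t,\sigma^*)$ conditional on having $i-1$ constraints. For $t=k(i-1)/n\le\hd$, this conditioning has probability $\Omega(n^{-1/2})$.

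Apply Proposition \ref{prop:forget} with a large integer $A''$, and put $N_0=n^{A''}$. The input of each call to $\Forget$ in line 6 has law $\mu_{\hG_{i-1}}$. So the expected running time of the trial under $\Pr^w$ is polynomial. By Markov's inequality, the probability of exceeding $n^{C_2}$ steps is as small as required once $C_2$ is large.

It remains to bound $w$. Let $z_i$ be the mean of $\psi_{a_i}$ under $\mu_{\hG_{i-1}}$, so that $\prod_iz_i=\hZ(\hG_{\hm})$. By reversibility, the pair $(\eta^l,\sigma_{i-1})$ has the law of the pair $(\sigma,\zeta)$ in Lemma \ref{lem:chain}. So the expected mutual information between $\eta^l_{\partial a_i}$ and $\sigma_{i-1}$ is $O(n^{1/2-A''})$. The $\eta^l$ are independent given $\sigma_{i-1}$. Hence, by Pinsker's inequality and Cauchy--Schwarz,
\[
\E^\circ[w_1\cdots w_{i-1}|w_i-z_i|]=O(n^{1/4-A''/2}).
\]
If $w_i>(1+1/n)z_i$, then $w_i\le(n+1)(w_i-z_i)$. Therefore
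\[
\Pr{}^w[w_i>(1+1/n)z_i]=O(n^{5/4-A''/2}).
\]
If none of these $\hm=O(n)$ events occurs, then $w=O(\hZ(\hG_{\hm}))$. Under $\Pr^w$, the graph $\hG_{\hm}$ is a flat planted graph conditioned on its number of constraints. Lemma \ref{lem:Z} now completes the proof, once $A''$ and $C_3$ are large.
\end{proof}

\section{Bounds on the expected error - Proof of Proposition \ref{prop:forget}}\label{sec:forget}

We first state the inequality for the pool. Let $\fb$ be a rooted hypertree of depth at most $r$, with set of constraints $T$. Its \emph{leaves} are the $N\le M$ vertices at depth exactly $r$, and its other vertices are \emph{interior}. Let $\iota$ be an injection from the leaves to $[M]$, and let $(\psi_a)_{a\in T}$ be weights.

For $c\in[q]$ and $\tau\in[q]^M$, give the root the spin $c$, and give each leaf $y$ the spin $\tau_{\iota(y)}$. Let $F_c(\tau)$ be the average of $\prod_{a\in T}\psi_a$ over the spins of the remaining vertices, and let $\bar F=\avg_cF_c$. If $\tau$ has law $\nu$, the interior spins are independent and uniform, and the weights are planted, then the weights have density $\nu(\bar F)$ relative to $\hP^{\otimes T}$. The posterior of the spin of the root is then
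\[
p_\nu(c)=\frac{\nu(F_c)}{q\,\nu(\bar F)}.
\]
Let $\E_0$ denote expectation over a uniformly random $\iota$ and independent weights from $\hP$. Define
\[
\cD_\fb(\nu,\pi)=\E_0\left[\nu(\bar F)\,\KL(p_\nu\|p_\pi)\right].
\]

\begin{proposition}\label{prop:pool}
For every $\Lambda\ge1$ there are $r$ and $M_0$ such that the following holds for all $M\ge M_0$ and $t\le\hd$. Let $\fb$ be the shape of $\bT(t,\hP)$ cut at depth $r$. If $\nu$ and $\pi$ are distributions on $[q]^M$ and $\pi\le\Lambda\upsilon$, then
\[
\E\left[\Ind\{N\le\sqrt M\}\,\cD_\fb(\nu,\pi)\right]\le\frac{\KL(\nu\|\pi)}{16M}.
\]
\end{proposition}

The proof of Proposition \ref{prop:pool} appears in Section \ref{sec:pool}.

\begin{proof}[Proof of Proposition \ref{prop:forget}]
Take $\Lambda$ from Lemma \ref{lem:density}, and then $r$ and $M_0$ from Proposition \ref{prop:pool}. We fix $M\ge M_0$ below. For $L\le\lceil A\log_2n\rceil$, let $\delta_L$ and $c_L$ be the suprema of the expected error and of the expected running time of $\Forget_L(\G^*_t,S,v)$. The suprema are over $t\le\hd$ and $|S|\le\log^3n-L\log n$, and $v$ is uniform outside $S$. A pool has at most $\log n$ vertices, so every recursive call respects the bound on the number of pins at its level. We show that
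\begin{equation}\label{eq:rec}
\delta_L\le\delta_{L-1}/2+O(n^{-A})\qquad\text{and}\qquad c_L\le O(1)\cdot(c_{L-1}+n^2).
\end{equation}
Since $\delta_0\le\log q$, this proves the proposition.

\smallskip\noindent\emph{The ball.}
The exploration of the ball around $v$ is dominated by $\bT(\hd,\hP)$ cut at depth $r$. So every exponential moment of $|T|$ is bounded, uniformly in $n$ and $t$. With $N=|Y|$, we also have $|U|+N\le1+(k-1)|T|$. In particular, $\Pr[k|T|>\log n]=n^{-\omega(1)}$. These balls contribute $n^{-\omega(1)}$ to $\delta_L$, and we exclude them from now on.

Let $\fb$ be the unweighted hypergraph formed by $T$, rooted at $v$, up to isomorphisms that fix $S$ pointwise. Call $\fb$ \emph{regular} if it is a hypertree, it has no pinned vertex, and $N\le\sqrt M$. With probability $1-o(1)$, the ball has no cycle and no pinned vertex. The exploration makes $O(\log n)$ Poisson draws, each with mean $t(1-O(\log n/n))$. So each regular $\fb$ has probability at most twice its probability under $\bT(t,\hP)$.

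\smallskip\noindent\emph{The rest of the graph.}
Condition on $\fb$ and $U$. In $\G^*_t$ the locations form a Poisson process that is independent of $\sigma^*$. Hence $(G',\sigma^*)$ is distributed as $(\G^*_t,\sigma^*)$ conditional on $U$ being isolated. Independently, the pool is a uniformly random sequence of distinct vertices outside $S\cup U$. Independently of both, the vertices of $Y$ occupy uniformly random positions in the pool.

We compare this with the \emph{standard law}, under which $G'\sim\G^*_t$ and the pool is an independent uniform sequence of $M'$ distinct vertices outside $S$. The set $U$ is isolated in $\G^*_t$ with probability at least $e^{-t|U|}$. So, given $\fb$ and $U$, the density of $(G',\text{pool})$ relative to the standard law is at most
\begin{equation}\label{eq:crude}
(1+o(1))\,e^{t|U|}\,\Ind\{U\text{ is isolated in }G'\}\le2e^{\hd|U|}.
\end{equation}
If $\fb$ is regular, then $U$ is a uniformly random subset of $V\setminus S$ of its size. Let $\mathcal J$ be the event that $G'$ has at most $ne^{-t}+n^{2/3}$ isolated vertices. Under the standard law, $\mathcal J$ has probability $1-n^{-\omega(1)}$, by bounded differences. Averaging \eqref{eq:crude} over $U$, we see that the density given a regular $\fb$ is at most
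\begin{equation}\label{eq:fine}
(1+o(1))\left(\frac{n+e^tn^{2/3}}{n-|S|}\right)^{|U|}\le2\qquad\text{on }\mathcal J.
\end{equation}

Let $\tau$ list the spins of $\sigma^*$ on the pool. Let $\pi$ be the law of $\tau$ given $G'$, $\sigma^*_S$ and the pool. Let $\nu$ be its law given also $\zeta$. After $K_0$ has been applied, the configuration has law $\mu_{G'}$ given $G'$ and the pool, and it still has the spins $\tau$ on the pool. So the law of $(\nu,\pi)$ given $G'$ and the pool does not depend on $\fb$ or $U$. By Lemma \ref{lem:chain}, the standard law satisfies
\begin{equation}\label{eq:leak}
\E_{\rm std}\KL(\nu\|\pi)\le M'\delta_{L-1}.
\end{equation}

\smallskip\noindent\emph{The error.}
The output is generated from $G$, the pool and $\zeta$. So the expected error is at most
\begin{equation}\label{eq:info}
I(\sigma^*_v;\zeta\mid G,\sigma^*_S,\text{pool}).
\end{equation}
Condition on $G'$, $\sigma^*_S$, the pool and the locations of $T$. Then $\sigma^*_v$ and the weights on $T$ are generated from $\tau$ and from the spins in $U\setminus S$, which $K_0$ discards. So they are independent of $\zeta$ given $\tau$. By data processing, \eqref{eq:crude} and \eqref{eq:leak}, the irregular balls contribute at most
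\[
\E\left[\Ind\{\fb\text{ is irregular}\}\cdot2e^{\hd|U|}\max\{M,N\}\right]\delta_{L-1}
\]
to \eqref{eq:info}. By the exponential moments, we can fix $M$ so large that the balls with $N>\sqrt M$ contribute at most $1/8$ to this expectation. The balls with a cycle or a pinned vertex contribute $o(1)$. The total is at most $\delta_{L-1}/4$.

Given a regular $\fb$, the quantity \eqref{eq:info} is exactly the expectation of $\cD_\fb(\nu,\pi)$. The events $\mathcal J$ and $\{\pi\le\Lambda\upsilon\}$ are determined by $G'$, $\sigma^*_S$ and the pool. By Lemma \ref{lem:density} and \eqref{eq:crude}, one of them fails with probability $O(n^{-A})$. On that event we bound the information by $\log q$. When both hold, we use \eqref{eq:fine}, the comparison of $\fb$ with the tree, Proposition \ref{prop:pool} and \eqref{eq:leak}. The contribution is at most
\[
2\cdot2\cdot\frac{\E_{\rm std}\KL(\nu\|\pi)}{16M}\le\frac{\delta_{L-1}}4.
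\]
This proves the first part of \eqref{eq:rec}.

\smallskip\noindent\emph{The running time.}
Fix $G'$, the pool and the locations of $T$, and average over the weights on $T$. The input of every call in line 8 has law $\mu_{G'}$, and so does $\zeta$. Let $c(\zeta)$ be the expected cost of one round of the loop. It does not depend on the weights on $T$. A round is accepted with probability $\kappa^{-|T|}\omega$, where $\omega=\sum_\eta P^*(\zeta,\eta)\psi_T(\eta)$. By Wald's identity, the loop has expected cost $\kappa^{|T|}c(\zeta)/\omega$.

As in the proof of Lemma \ref{lem:rev}, the weights on $T$ have density $\omega$ relative to $\hP^{\otimes T}$, given $\zeta$. So the average cost of the loop is at most $\kappa^{|T|}\E[c(\zeta)]$, where $\zeta\sim\mu_{G'}$. For such a $\zeta$, every call in line 10 also has input law $\mu_{G'}$. By \eqref{eq:crude},
\[
c_L\le O(n^2)+\E\left[2e^{\hd|U|}(1+\kappa^{|T|})\left(\max\{M,N\}\,c_{L-1}+O(n^2)\right)\right].
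\]
The exponential moments give the second part of \eqref{eq:rec}.
\end{proof}

\section{The pool inequality - Proof of Proposition \ref{prop:pool}}\label{sec:pool}

We may assume that $D=\KL(\nu\|\pi)$ is finite. In this section, $\E$ stands for $\E_0$ followed by the expectation over $\fb$ restricted to $N\le\sqrt M$. Constants $C_\Lambda$ may depend on the model and on $\Lambda$, but not on $r$, $M$ or $t$. Constants in $O_r(\cdot)$ may also depend on $r$. We repeatedly use that $0\le F_c\le\kappa^{|T|}$ and that all exponential moments of $|T|$ are $O_r(1)$.

\subsection{Expansion in the spins of the leaves}
Let $E_y$ be the operator that averages over the spin of the leaf $y$, and let $D_y=1-E_y$. For any ordering of the leaves,
\[
1=\prod_yE_y+\sum_yD_y\prod_{z\ne y}E_z+\sum_{y<y'}D_yD_{y'}\prod_{z<y',\,z\ne y}E_z.
\]
Apply this identity to $F_c$. By \eqref{eq:sym}, we get $F_c=1+F'_c+F''_c$, where
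\[
F'_c(\tau)=\sum\nolimits_y(\Theta_ye_{\tau_{\iota(y)}})(c).
\]
The remainder $F''_c$ is a sum of at most $q^2N^2$ terms of the form $H\cdot f(\tau_{\iota(y)})f'(\tau_{\iota(y')})$. Here $y\ne y'$, and $f,f'$ belong to a fixed orthonormal basis of $\cH$. The factor $H$ depends on $\tau$ and $\iota$ only through the spins of the other leaves, and $|H|\le\kappa^{|T|}$. By Lemma \ref{lem:tree},
\begin{equation}\label{eq:paths}
\E\sum\nolimits_y\|\Theta_y\|_{\HS}^2\le(t(k-1))^r\tr\Xi^r(\Id)\le q\alpha^r.
\end{equation}

\begin{lemma}\label{lem:L2}
Let $g_i=q(\nu_i-\pi_i)\in\cH$, where $\nu_i$ and $\pi_i$ are the marginals at coordinate $i$. For $N\le\sqrt M$ and every $c$,
\[
\sum\nolimits_i\|g_i\|^2\le C_\Lambda D\qquad\text{and}\qquad\E_0\left[\left((\nu-\pi)(F''_c)\right)^2\right]\le C_\Lambda N^4\kappa^{2|T|}\,\frac{D+D^2}{M^2}.
\]
\end{lemma}

\begin{proof}
Let $Q$ be a sum of functions, each of at most $j\le2$ coordinates, with $\upsilon(Q^2)\le1$. Hypercontractivity \cite[Chapter 10]{OD} gives $\|Q\|_{L^s(\upsilon)}\le(Cs)^{j/2}$ for all $s\ge2$, where $C$ depends only on $q$. Since $\pi\le\Lambda\upsilon$, the same bound holds under $\pi$, up to a factor $\Lambda$. It also holds for $X=hQ$, for any function $|h|\le1$. So $X$ is sub-Gaussian under $\pi$ if $j=1$, and sub-exponential if $j=2$. That is,
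\[
\log\pi\left(e^{x(X-\pi(X))}\right)\le C_\Lambda x^2
\]
for all real $x$ if $j=1$, and for $|x|\le1/C_\Lambda$ if $j=2$. The variational formula for relative entropy gives $x(\nu-\pi)(X)\le D+C_\Lambda x^2$. Optimising over $x$, we bound $((\nu-\pi)(X))^2$ by $C_\Lambda D$ if $j=1$, and by $C_\Lambda(D+D^2)$ if $j=2$.

Take $Q=\sum_if_i(\tau_i)$, where $f_i\in\cH$ and $\sum_i\|f_i\|^2=1$. Then $(\nu-\pi)(Q)=\sum_i\langle g_i,f_i\rangle$, and the first claim follows by duality. Next take $Q=\sum_{i\ne i'}b_{ii'}f(\tau_i)f'(\tau_{i'})$, for which $\upsilon(Q^2)\le2\sum b_{ii'}^2$. Duality gives
\[
\sum\nolimits_{i\ne i'}\left((\nu-\pi)\left(h\,f(\tau_i)f'(\tau_{i'})\right)\right)^2\le C_\Lambda(D+D^2).
\]
Consider one term of $F''_c$, and fix the weights and the positions of the other leaves. This fixes $H$, and $(\iota(y),\iota(y'))$ is uniform among $\Omega(M^2)$ pairs. The second claim follows from the last display and Cauchy--Schwarz over the terms.
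\end{proof}

We have $(\nu-\pi)(F'_c)=\sum_y(\Theta_yg_{\iota(y)})(c)$. By \eqref{eq:flat}, $\E_{\hP}\Theta_\psi=0$. So the terms of two leaves are orthogonal under $\E_0$, unless the leaves lie in the same constraint. A constraint has $k-1$ children. Hence \eqref{eq:paths} and Lemma \ref{lem:L2} give
\begin{equation}\label{eq:L2}
\E\avg_c\left((\nu-\pi)(F_c)\right)^2\le C_\Lambda\alpha^r\frac DM+O_r\left(\frac{D+D^2}{M^2}\right).
\end{equation}

\subsection{The exceptional event}
Let $\cE$ be the event that $|\pi(F_c)-1|>1/2$ for some $c$.

\begin{lemma}\label{lem:exc}
We have $\E[\kappa^{|T|}\avg_c(\pi(F_c)-1)^2]=O_r(1/M)$. Moreover, for every $\tau\in[q]^M$,
\[
\E[\bar F(\tau)\Ind_\cE]\le C_\Lambda\alpha^r/M+O_r(M^{-2}).
\]
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:L2} to the pair $(\pi,\upsilon)$, for which the relative entropy is at most $\log\Lambda$. So now $g_i=q\pi_i-1$ and $\sum_i\|g_i\|^2\le C_\Lambda$. The first claim follows from Lemma \ref{lem:L2} and Cauchy--Schwarz over the leaves.

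The operators $\Theta_y$ contract the supremum norm. So on $\cE$ at least one of the following holds:
\begin{enumerate}
\item $|\pi(F''_c)|>1/4$ for some $c$;
\item two leaves $y$ have $\|g_{\iota(y)}\|_\infty>1/(8N)$;
\item some leaf $y$ has $\|\Theta_yg_{\iota(y)}\|_\infty>1/8$.
\end{enumerate}
For (1) and (2) we use $\bar F\le\kappa^{|T|}$. By Lemma \ref{lem:L2}, the first event contributes $O_r(M^{-2})$. So does the second, since at most $C_\Lambda N^2$ coordinates $i$ have $\|g_i\|_\infty>1/(8N)$.

For (3), fix $y$ and $\iota$. The event depends only on the weights on the path to $y$. By \eqref{eq:flat}, integrating out the other weights removes their factors from $\bar F(\tau)$. Bound the factor of the last constraint on the path by $\kappa$. The remaining factors involve only interior vertices, so they average to $1$ by \eqref{eq:sym}. By Markov's inequality, (3) therefore contributes at most
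\[
64q\kappa\,\E\sum\nolimits_y\|\Theta_y\|_{\HS}^2\,\|g_{\iota(y)}\|^2\le C_\Lambda\alpha^r/M.\qedhere
\]
\end{proof}

\subsection{Pinning}

\begin{lemma}\label{lem:pin}
For every distribution $\nu$ on $[q]^M$,
\[
\E[\nu(\bar F)\chi^2(p_\nu)]\le C\alpha^r\,\KL(\nu\|\upsilon)/M+O_r(M^{-1/2}),
\]
where $C$ depends only on the model.
\end{lemma}

\begin{proof}
Let $\tau\sim\nu$, and let $i_1,i_2,\dots$ be a uniformly random ordering of $[M]$. Let $h_j$ be the expected relative entropy, with respect to the uniform distribution, of the law of $\tau_{i_{j+1}}$ given $\tau_{i_1},\dots,\tau_{i_j}$. The $h_j$ are non-decreasing and at most $\log q$. Their sum over $0\le j<M$ is $\KL(\nu\|\upsilon)$. With $J=\lfloor M/4\rfloor$, this gives $h_J\le2\KL(\nu\|\upsilon)/M$.

Choose $j$ uniformly from $\{0,\dots,J-1\}$, and reveal $\tau$ at $j$ random coordinates outside the range of $\iota$. Let $\nu'$ be the conditional law, and let $\nu''$ be the product of its marginals. Restricted to the range of $\iota$, the expected relative entropy of $\nu'$ with respect to $\nu''$ is
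\begin{equation}\label{eq:pin}
\avg_{j<J}\sum\nolimits_{l<N}(h_{j+l}-h_j)\le N^2(\log q)/J.
\end{equation}

We have $\nu(\bar F)\chi^2(p_\nu)=X((\nu(F_c))_c)$, where $X(b)=\avg_cb_c^2/\bar b-\bar b$ and $\bar b=\avg_cb_c$. The function $X$ is convex and Lipschitz on the non-negative orthant. By convexity, replacing $\nu$ by $\nu'$ can only increase the expectation. By \eqref{eq:flat}, each $F_c(\tau)$ has mean $1$ over the weights. So, by \eqref{eq:pin} and Pinsker's inequality, replacing $\nu'$ by $\nu''$ costs $O_r(M^{-1/2})$.

Given the revealed coordinates and their values, $\iota$ is a uniform injection into at least $3M/4$ coordinates. As $N\le\sqrt M$, its density relative to independent uniform choices is at most $3$. With independent choices, we are in the setting of Lemma \ref{lem:tree}, where $\fm$ is the empirical law of the unrevealed marginals of $\nu'$. Hence the expectation for $\nu''$ is at most $3C\alpha^r\E[x_0(\fm)]$. Finally, $\E[x_0(\fm)]\le2qh_J$.
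\end{proof}

\subsection{Conclusion}
Let $\Phi(x)=x\log x-x+1$, so that $0\le\Phi(x)\le(x-1)^2$ and $\pi(\Phi(\nu/\pi))=D$. The chain rule and Jensen's inequality give
\begin{equation}\label{eq:jensen}
\nu(\bar F)\,\KL(p_\nu\|p_\pi)\le\avg_c\,\pi(F_c)\,\Phi\left(\frac{\nu(F_c)}{\pi(F_c)}\right)\le\pi\left(\bar F\,\Phi(\nu/\pi)\right).
\end{equation}
By the last expression and Lemma \ref{lem:exc}, the event $\cE$ contributes at most
\begin{equation}\label{eq:onE}
C_\Lambda\alpha^rD/M+O_r(D/M^2).
\end{equation}

We have two bounds for the contribution of the complement of $\cE$. There, the middle expression in \eqref{eq:jensen} is at most $2\avg_c((\nu-\pi)(F_c))^2$. By \eqref{eq:L2}, the contribution is at most
\begin{equation}\label{eq:small}
C_\Lambda\alpha^rD/M+O_r((D+D^2)/M^2).
\end{equation}
Outside $\cE$ we also have $p_\pi\ge1/(3q)$. Hence
\[
\KL(p_\nu\|p_\pi)\le6\chi^2(p_\nu)+6\chi^2(p_\pi)\qquad\text{and}\qquad\chi^2(p_\pi)\le4\avg_c(\pi(F_c)-1)^2.
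\]
Note that $\KL(\nu\|\upsilon)\le D+\log\Lambda$. By Lemmas \ref{lem:exc} and \ref{lem:pin}, the contribution is also at most
\begin{equation}\label{eq:large}
C_\Lambda\alpha^rD/M+O_r(M^{-1/2}).
\end{equation}

Choose $r$ so that $C_\Lambda\alpha^r\le1/100$ in \eqref{eq:onE}, \eqref{eq:small} and \eqref{eq:large}. Then choose $s>0$ so that the term $O_r(D^2/M^2)$ is at most $D/(100M)$ whenever $D\le sM$. Use \eqref{eq:small} if $D\le sM$, and \eqref{eq:large} if $D>sM$. In either case, for large $M$, the remaining error terms add up to at most $D/(100M)$. The total is at most $4D/(100M)\le D/(16M)$. \hfill$\Box$

\section{Broadcasting with dummies - Proof of Lemma \ref{lem:tree}}\label{sec:tree}

Since $d<\drec$, Lemma \ref{lem:KS} in the appendix gives $d(k-1)\lambda(\cP)<1$. Fix $\alpha_0$ and $\alpha$ with $d(k-1)\lambda(\cP)<\alpha_0<\alpha<1$. As $\Theta_{\psi^\circ}=-\Theta_{\bar\psi}/B$, for all large $B$ we have
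\begin{equation}\label{eq:unifB}
\hd(k-1)\lambda(\hP)\le d(k-1)(\lambda(\cP)+1/B)\le\alpha_0\qquad\text{and}\qquad\hd\,\E_{\hP}\|\psi-1\|_\infty^2\le2d\kappa^2.
\end{equation}
The constants in the first step below depend only on these bounds, and so not on $B$ or $t$.

\smallskip\noindent\emph{One level of the tree.}
The posteriors $p_i$ of the children of the root, each given its own subtree, are independent and identically distributed. Write $g_i=qp_i-1$, $\Sigma=\E[gg^{\sf T}]$ and $x=\tr\Sigma=\E\|g\|^2$. Note that $\|\Sigma\|_{\HS}\le x\le\sqrt q\,\|\Sigma\|_{\HS}$. For a constraint $a$ at the root, with children $2,\dots,k$, put
\[
\gamma_a(c)=\avg_{\tau_2,\dots,\tau_k}\psi_a(c,\tau_2,\dots,\tau_k)\prod\nolimits_i(1+g_i(\tau_i)),\qquad W(c)=\prod\nolimits_a\gamma_a(c),\qquad\bar W=\avg_cW(c).
\]
In this step, $\E$ treats the weights at the root as independent draws from $\hP$. The planted weights have density $\bar W$, and the posterior of the root is $W/(q\bar W)$. So at the root, $\Sigma$ and $x$ become
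\[
\Sigma'=\E\left[(W-\bar W)(W-\bar W)^{\sf T}/\bar W\right]\qquad\text{and}\qquad x'=\tr\Sigma'.
\]
Let $\Omega=\E[(W-\bar W)(W-\bar W)^{\sf T}]$. We have $\|W-\bar W\|^2\le q\bar W^2$. Distinguishing whether $|\bar W-1|\le\varepsilon/2$, we get for every $\varepsilon\in(0,1)$
\begin{equation}\label{eq:denominator}
\|\Sigma'-\Omega\|_{\HS}\le\varepsilon\tr\Omega+C_\varepsilon\,\E(\bar W-1)^2.
\end{equation}
By \eqref{eq:flat}, $\E\gamma_a(c)=1$. The number of constraints at the root is Poisson, so $\E W(c)=1$ and
\[
\E[W(c)W(c')]=e^{\Gamma(c,c')},\qquad\text{where}\quad\Gamma(c,c')=t\,\E[(\gamma_a(c)-1)(\gamma_a(c')-1)].
\]

By \eqref{eq:sym}, $\gamma_a-1$ is a sum of multilinear terms, one for each non-empty set $J$ of children. The term of $J$ is $O(\|\psi_a-1\|_\infty\prod_{i\in J}\|g_i\|)$, and the term of $\{i\}$ is $\Theta g_i$ for the corresponding operator $\Theta$. By \eqref{eq:unifB}, $\Gamma=O(x)$. So \eqref{eq:denominator} gives
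\begin{equation}\label{eq:linear}
x'\le Cx.
\end{equation}

Suppose now that $\E g=0$. Then the terms of different sets $J$ are orthogonal, and $\Gamma$ is the kernel of $t(k-1)\Xi(\Sigma)$, up to $O(x^2)$. Hence $\Omega=t(k-1)\Xi(\Sigma)+O(x^2)$ and $\E(\bar W-1)^2=O(x^2)$. Take $\varepsilon$ small in \eqref{eq:denominator}. We find an $x_*>0$, independent of $B$, such that
\begin{equation}\label{eq:contract}
\|\Sigma'\|_{\HS}\le\alpha\|\Sigma\|_{\HS}\qquad\text{whenever }\E g=0\text{ and }\|\Sigma\|_{\HS}\le x_*.
\end{equation}
The condition $\E g=0$ holds at all interior vertices, because their spins are uniform.

\smallskip\noindent\emph{Reaching $x_*$.}
By non-reconstruction, choose $R$ so that the information that depth $R$ of $\bT(d,\cP)$ carries about the root is at most $x_*/(4q)$. Consider the broadcast on $\bT(\hd,\hP)$. The subtree reached from the root through constraints from the component $\cP$ is a copy of $\bT(d,\cP)$. Call its first $R$ levels $\mathcal T$.

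Reveal the spins at depth $R$ of $\mathcal T$. For every dummy whose parent lies in $\mathcal T$ above depth $R$, also reveal the spins of its children. Given these spins, the rest of depth $R$ is independent of the root. By the chain rule, each such dummy adds at most $\|\psi^\circ-1\|_\infty^2\le\kappa^2/B^2$ to the information about the root. Their expected number is at most $Bd\,\E|\mathcal T|$. So we can fix $B$ so large that the total information is at most $x_*/(2q)$. By thinning, this bound also holds for $\bT(t,\hP)$ with $t\le\hd$.

In the experiment that defines $x_{R+1}(\fm)$, the first $R$ levels form such a broadcast. Revealing the spins at depth $R$ can only increase the expected $\chi^2$. Hence $x_{R+1}(\fm)\le x_*$ for every $\fm$. By \eqref{eq:linear}, we also have $x_h(\fm)\le C^hx_0(\fm)$ for $h\le R+1$. Applying \eqref{eq:contract} at all further levels proves the lemma. \hfill$\Box$

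\section{Overlaps - Proofs of Lemmas \ref{lem:Z} and \ref{lem:density}}\label{sec:overlap}

For configurations $\sigma$ and $\sigma'$, define
\[
\xi(c,c')=\frac{q^2}n\left|\{v:\sigma_v=c,\ \sigma'_v=c'\}\right|-1\qquad\text{and}\qquad\Delta=\left(\avg_{c,c'}\xi(c,c')^2\right)^{1/2}.
\]
Unless stated otherwise, $\sigma$ and $\sigma'$ are independent samples from $\mu_G$, where $G=\G^*_t$. We may identify $\sigma$ with $\sigma^*$. All bounds are uniform in $t\le\hd$.

\begin{lemma}\label{lem:macro}
For every fixed $\varepsilon>0$, we have $\Pr[\Delta>\varepsilon]\le\exp(-\Omega(n^{1/4}))$.
\end{lemma}

\begin{proof}
Fix $\varepsilon'>0$. By Lemma \ref{lem:tree}, there is an $R$ such that, in the broadcast on $\bT(t,\hP)$, the posterior of the root given depth $R$ is within $\varepsilon'$ of uniform in expected total variation distance. Choose $s$ so that the tree cut at depth $R$ has more than $s$ vertices with probability at most $\varepsilon'$.

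Let $u_1,\dots,u_\ell$ be independent uniform vertices, where $\ell=\lceil n^{1/4}\rceil$. Explore their balls of radius $R$ in turn, one constraint at a time. Abandon an exploration when it exceeds $s$ vertices or meets a vertex that has been seen before. Call $j$ \emph{clean} if its exploration is completed. The clean balls are disjoint hypertrees. Given the past, each exploration is within $o(1)$ of the same exploration of the tree, in total variation.

For clean $j$, let $p_j$ be the law of $\sigma_{u_j}$ given $G$ and the spins at the leaves of its ball. Let $X_j$ be the total variation distance between $p_j$ and the uniform distribution. For the other $j$, let $X_j=1$. The bounds in the rest of the proof each fail with probability $e^{-\Omega(\ell)}$.

The expectation of $X_j$ given all locations depends only on the outcome of the $j$-th exploration. By Azuma's inequality, these conditional expectations sum to at most $3\varepsilon'\ell$. Given the locations, the $X_j$ are independent, so $\sum_jX_j\le4\varepsilon'\ell$. Now condition on $G$, on $\sigma'$, and on $\sigma$ outside the interiors of the clean balls. The spins $\sigma_{u_j}$ with $j$ clean are then independent, with laws $p_j$. By Hoeffding's inequality, for all $c,c'$,
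\[
\left|\avg_j\Ind\{\sigma'_{u_j}=c'\}\left(\Ind\{\sigma_{u_j}=c\}-1/q\right)\right|\le5\varepsilon'.
\]
The $u_j$ are independent of $(\sigma,\sigma')$. So the same average over all vertices is at most $6\varepsilon'$ in absolute value. Finally, $\sigma'$ is uniformly distributed, so it uses each spin on a fraction $1/q\pm\varepsilon'$ of the vertices. Hence $\Delta=O(q^2\varepsilon')$.
\end{proof}

\begin{lemma}\label{lem:second}
There are $\varepsilon,c,C>0$ such that, for all $x\ge0$,
\[
\E\left[\hZ(\G^*_t)\,\Ind\{x\le\Delta\le\varepsilon\}\right]\le n^Ce^{-cnx^2}.
\]
\end{lemma}

\begin{proof}
The density of $\G^*_t$ relative to $\G_t$ is $\hZ$. So the left-hand side equals the expectation of $\E[\psi_{\G_t}(\sigma)\psi_{\G_t}(\sigma')]\Ind\{x\le\Delta\le\varepsilon\}$ for independent \emph{uniform} $\sigma$ and $\sigma'$. By \eqref{eq:flat}, the inner expectation is $\exp(tn\Gamma(\xi)/k+O(1))$, where
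\[
\Gamma(\xi)=\E_{\hP}\,\avg_{\tau,\tau'\in[q]^k}(\psi(\tau)-1)(\psi(\tau')-1)\prod\nolimits_{i\le k}(1+\xi(\tau_i,\tau'_i)).
\]
The term $O(1)$ accounts for the vertices of a location being distinct. By \eqref{eq:sym}, the terms of degree $0$ and $1$ in $\xi$ vanish. The terms of degree $2$ sum to $\binom k2\langle\xi^\circ,\Xi(\xi^\circ)\rangle_{\HS}$, where $\xi^\circ$ is the compression of the kernel $\xi$ to $\cH$. By Lemma \ref{lem:tree},
\[
t\,\Gamma(\xi)/k\le\alpha\Delta^2/2+O(\Delta^3).
\]
There are at most $(n+1)^{q^2}$ values of $\xi$. For uniform $\sigma$ and $\sigma'$, each has probability at most $\exp(-n\Delta^2/2+O(n\Delta^3))$. Since $\alpha<1$, the lemma follows for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:Z}]
We have $\Pr[\hZ>x]\le\Pr[\Delta>\varepsilon]+\E[\hZ\Ind\{\Delta\le\varepsilon\}]/x$. Apply Lemmas \ref{lem:macro} and \ref{lem:second}.
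\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:density}]
Since $\hZ$ is the density of $\G^*_t$, we have $\Pr[\hZ(\G^*_t)<z]\le z$. Hence, by Lemma \ref{lem:second},
\[
\Pr[n^{-1/4}\le\Delta\le\varepsilon]\le z+z^{-1}n^Ce^{-c\sqrt n}\qquad\text{for all }z>0.
\]
Together with Lemma \ref{lem:macro}, this gives $\Pr[\Delta\ge n^{-1/4}]\le\exp(-\Omega(n^{1/4}))$.

Let $|S'|\le2\log^3n$, and now draw $\sigma'$ from $\mu_G$ conditional on $\sigma'_{S'}=\sigma_{S'}$. The density of this pair relative to $\mu_G\otimes\mu_G$ is at most $1/\mu_G(\sigma_{S'})$. Moreover, $\mu_G(\sigma_{S'})<z$ has probability at most $q^{|S'|}z$. So the bound $\exp(-\Omega(n^{1/4}))$ also holds for this pair.

Let $p_u$ be the law of $\sigma_u$ given $G$ and $\sigma_{S'}$. Then $\avg_u\chi^2(p_u)=\E[\avg_c\xi(c,c)\mid G,\sigma_{S'}]$. By Markov's inequality, with probability $1-n^{-\omega(1)}$,
\begin{equation}\label{eq:marg}
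\avg_u\chi^2(p_u)=O(n^{-1/4}).
\end{equation}

Reveal $y_1,\sigma_{y_1},y_2,\sigma_{y_2},\dots$ in turn. Call step $j$ \emph{biased} if some value of $\sigma_{y_j}$ has probability more than $(1+1/M)/q$, given $G$, $\sigma_S$ and the earlier spins. Apply \eqref{eq:marg} with $S'=S\cup\{y_1,\dots,y_{j-1}\}$. When it holds, step $j$ is biased with conditional probability $O(n^{-1/4})$. So there are at most $4A$ biased steps, with probability $1-O(n^{-A})$. In that case, the vector $\tau^*$ of revealed spins satisfies
\[
\pi(\tau^*)\le(1+1/M)^Mq^{4A}q^{-M}\le\Lambda q^{-M}.
\]
If some $\tau$ has $\pi(\tau)>\Lambda q^{-M}$, then $\tau^*=\tau$ with conditional probability at least $q^{-M}$. So such a $\tau$ exists with probability at most $q^M\cdot O(n^{-A})=O(n^{-A})$.
\end{proof}

\section{Proofs of results in Section \ref{sec:apps}}\label{sec:appproofs}

In each model, divide every weight function by its average. This leaves the Gibbs distribution unchanged and gives \eqref{eq:sym}. For NAE-$k$-SAT and the $k$-spin model we have $\bar\psi\equiv1$, so $\phi\equiv1$. For the Potts model, $\phi(\sigma)$ is, up to $O(1/n)$, a decreasing affine function of $\sum_c\rho_\sigma(c)^k$, and this function equals $1$ at the uniform distribution. So in all cases $\phi^m=O(1)$ uniformly in $\sigma$, and $\E Z(\G)=\Theta(q^n)$.

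We use two known results about these models, proved in \cite{CEJKK} for positive weights and in \cite{CKM} for hard constraints. They are collected for exactly our list of models in \cite[Sections 5.1 and 17]{Ef}. Both concern the condensation threshold $d_{\rm cond}$.
\begin{enumerate}
\item The tree reconstruction threshold satisfies $\drec\le d_{\rm cond}$.
\item If $d<d_{\rm cond}$, then for every $\omega\to\infty$ we have $\log Z\ge\log\E Z-\omega$ with probability $1-o(1)$, where the expectation is taken given the number of constraints.
\end{enumerate}
Let $\cC_n=\{G:Z(G)\ge q^n/n\}$. For $d<\drec$, the input lies in $\cC_n$ with probability $1-o(1)$. On $\cC_n$, the density $q^n\phi(\sigma)^m/Z(G)$ is $O(n)$. So the inequality in $\CQ$ holds with $A_0=2$.

The proof of Theorem \ref{thm:main} shows that $\Sampler$ succeeds on all of $\cC_n$ outside a set of probability $O(1/n)$, uniformly in $m$. The graph $\G$ has no repeated hyperedge with probability $\Omega(1)$, so the conclusion holds for $\bH(n,m,k)$. For the binomial model, condition on the number of hyperedges and use a slightly larger $d<\drec$.

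It remains to check the explicit ranges for $q=k=2$. There, $\Theta_\psi$ is multiplication by $\theta=\tanh(\beta/2)$ for the Ising model, and by $\theta=\tanh(\beta J)$ for the spin-glass. By \cite{EKPS}, the information that depth $h$ carries about the root is at most $\sum_y\Theta_y^2$, where $y$ ranges over depth $h$. This sum has expectation $(d\,\E\theta^2)^h$. So $d\,\E\theta^2<1$ implies $d<\drec$. This proves Theorems \ref{thm:potts}, \ref{thm:nae} and \ref{thm:spin}. \hfill$\Box$

\appendix
\section{Proof of a standard result}

The following is the Kesten--Stigum bound \cite{KS} in our setting.

\begin{lemma}\label{lem:KS}
If $\vartheta=d(k-1)\lambda(\cP)>1$, then non-reconstruction fails for $\bT(d,\cP)$.
\end{lemma}

\begin{proof}
Let $o$ be the root, and let $X_h=\sum_y\Theta_ye_{\sigma_y}$, where $y$ ranges over depth $h$. Given the weights, $\E[e_{\sigma_y}\mid\sigma_o]=\Theta_y^{\sf T}e_{\sigma_o}$. Hence
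\[
\E\langle X_h,e_{\sigma_o}\rangle=(d(k-1))^h\tr\Xi^h(\Id)\ge\vartheta^h.
\]
The inequality holds because $\lambda(\cP)^h=\|\Xi^h\|\le\E\|\Theta_y\|_{\HS}^2=\tr\Xi^h(\Id)$.

In $\E\|X_h\|^2$, consider the pairs of vertices whose paths from the root share exactly $j$ constraints. Averaging over the two separate parts of the paths gives a factor $O(\vartheta^{h-j})$ for each, and the common part gives $O(\vartheta^j)$. So $\E\|X_h\|^2=O(\sum_{j\le h}\vartheta^{2h-j})=O(\vartheta^{2h})$. The vector $X_h$ is determined by the weighted tree and the spins at depth $h$. By Cauchy--Schwarz, the posterior $p$ of the root therefore satisfies $\E\chi^2(p)=\Omega(1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJ} K. Anand and M. Jerrum. Perfect sampling in infinite spin systems via strong spatial mixing. \emph{SIAM J. Comput.} 51, 2022.

\bibitem{BHLLR} F. Bencs, B. Huang, D. Z. Lee, K. Liu and G. Regts. On zeros and algorithms for disordered systems II: the antiferromagnetic Ising model up to Kesten--Stigum. arXiv:2610.40598, 2026.

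\bibitem{BG} S. Bobkov and F. G\"otze. Exponential integrability and transportation cost related to logarithmic Sobolev inequalities. \emph{J. Funct. Anal.} 163, 1999.

\bibitem{CEJKK} A. Coja-Oghlan, C. Efthymiou, N. Jaafari, M. Kang and T. Kapetanopoulos. Charting the replica symmetric phase. \emph{Comm. Math. Phys.} 359, 2018.

\bibitem{CKM} A. Coja-Oghlan, T. Kapetanopoulos and N. M\"uller. The replica symmetric phase of random constraint satisfaction problems. \emph{Combin. Probab. Comput.} 29, 2020.

\bibitem{Ef12} C. Efthymiou. A simple algorithm for random colouring $G(n,d/n)$ using $(2+\epsilon)d$ colours. \emph{SODA}, 2012.

\bibitem{Ef} C. Efthymiou. On sampling symmetric Gibbs distributions on sparse random graphs and hypergraphs. arXiv:2007.07145.

\bibitem{EZ} C. Efthymiou and K. Zampetakis. On sampling diluted spin-glasses with unbounded interactions. arXiv:2603.22432, 2026.

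\bibitem{EKPS} W. Evans, C. Kenyon, Y. Peres and L. Schulman. Broadcasting on trees and the Ising model. \emph{Ann. Appl. Probab.} 10, 2000.

\bibitem{GSZ} A. Galanis, D. \v{S}tefankovi\v{c} and X. Zhang. Simulated annealing and non-reconstruction for general spin systems on random regular graphs. arXiv:2612.35408, 2026.

\bibitem{GZ} A. Galanis and X. Zhang. Sampling colourings of $G(n,d/n)$ down to non-reconstruction. arXiv:2611.40185, 2026.

\bibitem{GZind} A. Galanis and X. Zhang. Sampling independent sets on random regular graphs throughout non-reconstruction. arXiv:2612.25081, 2026.

\bibitem{HLM} B. Huang, R. Li and A. Montanari. Sampling from the antiferromagnetic Potts model via masked diffusions and belief propagation. arXiv:2612.45123, 2026.

\bibitem{KS} H. Kesten and B. Stigum. Additional limit theorems for indecomposable multidimensional Galton--Watson processes. \emph{Ann. Math. Statist.} 37, 1966.

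\bibitem{PNAS} F. Krzakala, A. Montanari, F. Ricci-Tersenghi, G. Semerjian and L. Zdeborov\'a. Gibbs states and the set of solutions of random constraint satisfaction problems. \emph{PNAS} 104, 2007.

\bibitem{LY} Z. Li and K. Yang. Rapid mixing for sampling colorings of random graphs up to tree uniqueness threshold. arXiv:2610.25391, 2026.

\bibitem{LMRW} K. Liu, S. Mohanty, A. Rajaraman and D. X. Wu. Fast mixing in sparse random Ising models. \emph{FOCS}, 2024.

\bibitem{MM} M. M\'ezard and A. Montanari. Reconstruction on trees and spin glass transition. \emph{J. Stat. Phys.} 124, 2006.

\bibitem{Mon} A. Montanari. Estimating random variables from random sparse observations. \emph{European Trans. Telecomm.} 19, 2008.

\bibitem{MRT} A. Montanari, R. Restrepo and P. Tetali. Reconstruction and clustering in random constraint satisfaction problems. \emph{SIAM J. Discrete Math.} 25, 2011.

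\bibitem{Neal} R. Neal. Annealed importance sampling. \emph{Stat. Comput.} 11, 2001.

\bibitem{OD} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{OAI} OpenAI. The exact reconstruction threshold for the three-state symmetric channel. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{RT} P. Raghavendra and N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. \emph{SODA}, 2012.

\bibitem{Sch} L. Schiller. Glauber dynamics for antiferromagnetic spin systems on $G(n,d/n)$: rapid mixing up to uniqueness for colorings and beyond uniqueness for Potts and hard-core. arXiv:2611.12444, 2026.

\bibitem{Sly} A. Sly. Reconstruction for the Potts model. \emph{Ann. Probab.} 39, 2011.

\bibitem{Weitz} D. Weitz. Counting independent sets up to the tree threshold. \emph{STOC}, 2006.

\bibitem{kSAT} \emph{Sampling solutions of random $k$-SAT up to the reconstruction threshold}. arXiv:2612.35227, 2026.

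\bibitem{Count} \emph{Zero-freeness and approximate counting for Potts antiferromagnets on sparse Erd\H{o}s--R\'enyi random graphs under condensation}. arXiv:2612.39532, 2026.

\end{thebibliography}

\end{document}
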